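\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\bCP}{\overline{\mathbb{CP}^2}}
\newcommand{\Xo}{X^{\circ}}
\newcommand{\del}{\partial}
\newcommand{\Wh}{\mathrm{Wh}}

\begin{document}

\title[Sharp genus bounds in arbitrary four-manifolds]{Sharp genus bounds for topologically slice knots in arbitrary four-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
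We show that for every closed smooth four-manifold $X$ there is a topologically slice knot that bounds no smooth null-homologous disk in $X \setminus \mathring{B}^4$. This answers a question of Manolescu, Marengon and Piccirillo. More precisely, for each $n$ we find a knot with trivial Alexander polynomial whose smooth null-homologous surfaces have genus at least $n-b_2^+(X)$, in every $X$ without $2$-torsion in homology. The bound is attained for all values of $b_2^+ \leq n$. We also show that no closed four-manifold smoothly slices all topologically slice links, even when the homology classes of the disks are unrestricted. The proofs apply an instanton inequality of Daemi, Liu and Miller Eismeier to cyclic branched covers of large degree.
\end{abstract}
\maketitle

\section{Introduction}
The difference between smooth and topological sliceness is one of the basic phenomena of dimension four. By Freedman's work \cite{FQ}, a knot with Alexander polynomial $1$ bounds a locally flat disk in $B^4$, yet many such knots bound no smooth disk there. It is natural to ask whether this difference disappears when the ball is replaced by a sufficiently complicated four-manifold.

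Let $X$ be a closed smooth four-manifold and set $\Xo = X \setminus \mathring{B}^4$. Every knot bounds a smooth disk in $(S^2 \times S^2)^\circ$ \cite{Norman}, so we must restrict the homology class. Following \cite{MMP}, a knot $K \subset S^3$ is \emph{H-slice in $X$} if it bounds a smooth null-homologous disk in $\Xo$. Signatures show that no $X$ makes all knots H-slice \cite{KR}, but they say nothing about topologically slice knots. Manolescu, Marengon and Piccirillo asked whether every closed four-manifold admits a knot that is topologically but not smoothly H-slice in it \cite[Question 6.3]{MMP}.

Smooth obstructions to H-sliceness have been found in three settings. In definite manifolds one can use the invariant $\tau$ \cite{OSz}, among many others. In manifolds with suitable non-vanishing Bauer--Furuta invariants there are adjunction inequalities \cite{MMP, IMT, BarQP}. In spin manifolds there are inequalities of $10/8$ type \cite{MMP, KMT}. None of these three settings includes $\#^a \CP \#^b \bCP$ with $a,b>0$.

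In this paper we give bounds that hold in every four-manifold and depend only on its Betti numbers. Write $\F=\Z/2$, let $t(X) = \dim H_1(X;\F) - b_1(X)$, and put
\[
\beta^{\pm}(X) = b_2^{\pm}(X) + t(X), \qquad \beta(X) = \beta^+(X)+\beta^-(X) = \dim H_2(X;\F).
\]
Thus $\beta^\pm = b_2^\pm$ when $H_1(X;\Z)$ has no $2$-torsion. Let $D$ be the untwisted, positively clasped Whitehead double of the right-handed trefoil. Our first result answers the question above.

\begin{theorem}
\label{thm:main}
Let $X$ be any closed four-manifold. If $n > 2\beta^+(X)$, then the knot $\#^n D$ is topologically H-slice, but not smoothly H-slice, in $X$.
\end{theorem}

With a different choice of companion we obtain the optimal bound. Let $g^H_X(K)$ denote the least genus of a smooth null-homologous surface in $\Xo$ with boundary $K$.

\begin{theorem}
\label{thm:sharp}
For every $n \geq 1$ there is a knot $K_n$ with Alexander polynomial $1$ such that
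\[
g^H_X(K_n) \geq n - \beta^+(X)
\]
for all closed four-manifolds $X$. If $X = \#^a \CP \#^b \bCP$ or $X=\#^a (S^2 \times S^2)$, with $a, b \geq 0$, then
\[
g^H_X(K_n) = \max\{n-a,0\}.
\]
\end{theorem}

The knot $K_n$ is the connected sum of $n$ copies of the Whitehead double of the $(p,1)$-cable of the trefoil, where $p$ is large compared to $n$.

\begin{remark}
The least $a$ such that $K$ is H-slice in $\#^a\CP$ is called the $\CP$-slicing number of $K$ \cite{KMRS}. The least $a$ such that $K$ is H-slice in $\#^a(S^2\times S^2)$ is its stabilizing number \cite{CN}. For $K_n$ both numbers equal $n$ in the smooth category and $0$ in the topological one. Previously, Kjuchukova, Miller, Ray and Sakall{\i} \cite{KMRS} showed that the smooth and topological $\CP$-slicing numbers can differ. Konno, Miyazawa and Taniguchi \cite{KMT} showed that the gap between the two stabilizing numbers is unbounded.
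\end{remark}

The knots $K_n$ are H-slice in definite manifolds of large rank. There are also topologically slice knots that need both parts of the intersection form to be large.

\begin{theorem}
\label{thm:both}
For every $m$ there is a knot $K$ with Alexander polynomial $1$ such that
\[
g^H_X(K) \geq m - \min\{\beta^+(X), \beta^-(X)\}
\]
for all closed four-manifolds $X$.
\end{theorem}

For links we can drop the condition on homology classes. A link is \emph{slice in $X$} if its components bound disjoint smooth disks in $\Xo$.

\begin{theorem}
\label{thm:links}
For every closed four-manifold $X$ there is a link that bounds disjoint locally flat disks in $B^4$ but is not slice in $X$. It can be taken to have $\beta(X)+1$ components, and $\beta(X)/2+1$ components if $X$ is spin.
\end{theorem}

The second count is optimal for $\#^a(S^2 \times S^2)$, since every link with $a$ components is slice there. See \cite{MM} for earlier work on non-slice links in $S^2 \times S^2$.

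These results come from a genus inequality for arbitrary knots. Fr{\o}yshov \cite{Froyshov} used mod $2$ instanton homology to define an integer invariant $q_3$ of homology three-spheres. Daemi, Liu and Miller Eismeier \cite{DLME} extended it to $\F$-homology spheres and proved that it is controlled by the Betti numbers of \emph{indefinite} cobordisms. Their theorem is the only gauge theory we use. For $N$ a power of $2$, let $M_N(K)$ be the $N$-fold cyclic branched cover of $K$, and define
\[
s_N(K) = \sum_{j=1}^{N-1} \sigma_K(e^{2\pi i j/N}), \qquad Q_N(K) = -q_3(M_N(K)) - \tfrac12 s_N(K),
\]
where $\sigma_K$ is the Levine--Tristram signature function.

\begin{theorem}
\label{thm:ineq}
Let $X$ be a closed four-manifold and let $N \geq 2$ be a power of $2$. Let $\Sigma \subset \Xo$ be an oriented surface of genus $g$ with boundary a knot $K$, such that $[\Sigma]=0$ in $H_2(X;\Z/N)$. Then
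\[
-N\beta^-(X) - (N-1)g \ \leq\ Q_N(K) + \frac{N^2-1}{6N}\,[\Sigma]^2 \ \leq\ N\beta^+(X) + (N-1)g.
\]
\end{theorem}

Feeding branched covers into a homology cobordism invariant is a familiar strategy; compare \cite{MO, Jabuka, BarCov, KMT}. The main work lies in finding topologically slice knots for which $Q_N$ is as large as their genus allows. We do this in Section~\ref{sec:doubles}, by building a negative definite cobordism from the $N$-fold cover of a Whitehead double to a connected sum of $N-1$ Poincar\'e spheres. For double covers, definite cobordisms of this kind were used by Hedden and Kirk \cite{HK}, and the idea of producing them from crossing changes goes back to Cochran and Gompf \cite{CG}. Double covers suffice for Theorem~\ref{thm:main}, but they lose a factor of $2$ in front of $\beta^+$. Theorem~\ref{thm:sharp} uses covers of degree greater than $n$.

\subsection{Conventions}
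Manifolds are compact, connected and smooth, and so are surfaces, which are properly embedded. Both are oriented unless we say otherwise. We identify $H_2(\Xo,\del\Xo)$ with $H_2(X)$. The right-handed trefoil is denoted by $T$ and has signature $-2$. The Poincar\'e sphere $P$ is oriented so that $S^3_{+1}(T) = -P$. Blowing down a $(-1)$-framed unknot adds a right-handed full twist to the strands that pass through it.

\subsection{Organization of the paper}
Section~\ref{sec:slice} describes Whitehead doubles by surgery and constructs the surfaces that realize our bounds. Section~\ref{sec:covers} computes the homology of branched covers of arbitrary four-manifolds. Section~\ref{sec:instanton} proves Theorem~\ref{thm:ineq}. Section~\ref{sec:doubles} computes $Q_N$ for our examples. Theorems~\ref{thm:main}, \ref{thm:sharp}, \ref{thm:both} and \ref{thm:links} are proved in Section~\ref{sec:applications}, and Section~\ref{sec:open} collects some questions.

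\section{Whitehead doubles and H-sliceness}
\label{sec:slice}
For a knot $J$, let $\Wh(J)$ be its untwisted Whitehead double with positive clasp. It has Alexander polynomial $1$ and a Seifert surface of genus one. For a framed link $L \subset S^3$ we write $S^3(L)$ for the result of surgery on $L$.

We will use the following standard description. Let $U \cup c \cup \eta$ be the Borromean rings. Let $x$ be a small meridian of $\eta$, and let $x(J)$ be the result of tying $J$ into $x$ inside a small ball. Define a framed link
\[
L(J) = c \cup \eta \cup x(J), \qquad \text{with framings } +1,\ 0,\ 0.
\]

\begin{lemma}
\label{lem:description}
Surgery on $L(J)$ gives $S^3$ and takes $U$ to $\Wh(J)$.
\end{lemma}

\begin{proof}
The unknot $c$ bounds a disk that misses $\eta \cup x(J)$ and meets $U$ twice, with opposite signs. Blowing down $c$ adds a left-handed full twist to these two strands, which creates a positive clasp. So $U$ becomes the positive Whitehead pattern in the solid torus complementary to $\eta$, and the other two framings do not change. Next, $(0,0)$-surgery on $\eta \cup x(J)$ replaces a tubular neighborhood of $\eta$ by the exterior of $J$, matching the meridian and longitude of $\eta$ with the longitude and meridian of $J$. This is the untwisted satellite construction.
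\end{proof}

\begin{lemma}
\label{lem:upper}
For every knot $J$, the double $\Wh(J)$ is H-slice in $\CP$ and in $S^2 \times S^2$.
\end{lemma}

\begin{proof}
Changing one positive crossing in the clasp unknots $\Wh(J)$. As in \cite[Example 2.3]{MMP}, this gives a null-homologous disk in punctured $\CP$.

The double of the $0$-trace of any knot is $S^2\times S^2$; see \cite[Section 5.1]{GS}. Applying this to the mirror of $J$, we see that $J$ bounds a disk of self-intersection $0$ in punctured $S^2 \times S^2$. Take two disjoint parallel copies of this disk, with opposite orientations, and join them by a twisted band. The result is a null-homologous disk with boundary $\Wh(J)$; compare \cite[Lemma 2.10]{MMP}.
\end{proof}

The same doubling argument, applied to the $0$-trace of a link, shows that every $a$-component link is slice in $\#^a(S^2\times S^2)$.

\section{Branched covers}
\label{sec:covers}
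The computation below is classical when $H_1(X)=0$; see \cite{Rokhlin, Viro, Gilmer}. We include the proof because we need it for arbitrary $X$.

\begin{proposition}
\label{prop:cover}
Let $N \geq 2$ be a power of $2$, and let $\Sigma \subset \Xo$ be a surface with boundary a knot $K$ and with $[\Sigma]=0 \in H_2(X;\Z/N)$. If $N=2$, we allow $\Sigma$ to be non-orientable. Then $M_N(K)$ is an $\F$-homology sphere, and it bounds a four-manifold $W$ with $H_1(W;\F)=0$ and
\begin{equation}
\label{eq:b2}
b_2(W) = N\beta(X) + (N-1)\,b_1(\Sigma).
\end{equation}
If $\Sigma$ is oriented, then moreover
\begin{equation}
\label{eq:sig}
\sigma(W) = N\sigma(X) + s_N(K) - \frac{N^2-1}{3N}\,[\Sigma]^2.
\end{equation}
\end{proposition}

\begin{proof}
Let $E$ be the exterior of $\Sigma$ in $\Xo$, and let $\mu$ be a meridian of $\Sigma$. In the exact sequence
\[
H^1(E;\Z/N) \to H^2(\Xo,E;\Z/N) \to H^2(\Xo;\Z/N),
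\]
the Thom class maps to the Poincar\'e dual of $[\Sigma]$, which is zero. Hence there is a homomorphism $\varphi \colon \pi_1(E) \to \Z/N$ with $\varphi(\mu)=1$.

Let $d = \dim H_1(X;\F)$. Choose $d$ disjoint loops in the interior of $E$ that form a basis of $H_1(X;\F)$. After adding meridians to them, we may assume that $\varphi$ vanishes on each loop. Surgery on the loops gives a closed manifold $X'$ with $H_1(X';\F)=0$ and $\sigma(X')=\sigma(X)$. Computing $\chi(X)$ with $\F$ coefficients, we get
\[
\chi(X') = \chi(X)+2d = 2+\beta(X).
\]
The surface $\Sigma$ now lies in $(X')^\circ$. In the oriented case its self-intersection is unchanged, since this is the normal Euler number relative to the Seifert framing of $K$. The map $\varphi$ descends to $G=\pi_1(E')$, where $E'$ is the new exterior. Let $W$ be the corresponding $N$-fold cover of $(X')^\circ$ branched along $\Sigma$. Its boundary is $M_N(K)$.

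Because $H_1(X';\F)=0$ and $\Sigma$ is connected, $H_1(G;\F)$ is generated by $\mu$. Let $H=\ker\varphi$, and let $H^2$ be the subgroup generated by the squares of elements of $H$, so that $H/H^2 = H_1(H;\F)$. Then $G/H^2$ is a finite $2$-group whose mod $2$ abelianization is generated by $\mu$. By the Burnside basis theorem, $G/H^2$ is cyclic with generator $\mu$. Therefore $H_1(H;\F)$ is generated by $\mu^N$. This loop bounds a disk in $W$, so $H_1(W;\F)=0$. The same argument applied to the group of $K$ shows that $H_1(M_N(K);\F)=0$.

It follows that $b_1(W)=b_3(W)=0$. Thus
\[
1+b_2(W)=\chi(W) = N\bigl(1+\beta(X)\bigr) - (N-1)\bigl(1-b_1(\Sigma)\bigr),
\]
which is \eqref{eq:b2}.

For \eqref{eq:sig}, let $W_0$ be the $N$-fold cover of $B^4$ branched along a pushed-in Seifert surface for $K$. Its signature is $s_N(K)$ \cite{Viro}. The closed manifold $W \cup -W_0$ is an $N$-fold cyclic cover of $X'$, branched along a surface of self-intersection $[\Sigma]^2$. By the $G$-signature theorem \cite{Hirzebruch}, its signature is $N\sigma(X') - \frac{N^2-1}{3N}[\Sigma]^2$. Novikov additivity completes the proof.
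\end{proof}

\section{Instanton inequalities}
\label{sec:instanton}

\subsection{Fr{\o}yshov's invariant}
We use $q_3$ only through the following statement.

\begin{theorem}[Daemi--Liu--Miller Eismeier {\cite[Theorem 2]{DLME}}]
\label{thm:DLME}
The integer-valued invariant $q_3$ of $\F$-homology three-spheres has the following properties.
\begin{enumerate}[(a)]
\item $q_3(-Y)=-q_3(Y)$.
\item If $W$ is a cobordism from $Y$ to $Y'$ and $H_1(W;\Z)$ has no $2$-torsion, then
\[
-b_2^+(W) \leq q_3(Y')-q_3(Y) \leq b_2^-(W).
\]
\item If $Y$ is an integral homology sphere, then $q_3(Y\# P)=q_3(Y)+1$.
\end{enumerate}
\end{theorem}

By (a) and (c) we have $q_3(S^3)=0$ and
\begin{equation}
\label{eq:P}
q_3\bigl(\#^k (-P)\bigr) = -k \qquad \text{for all } k \geq 0.
\end{equation}
Removing a ball from a four-manifold $W$ with $H_1(W;\F)=0$ and boundary $Y$, we obtain from (b) that
\begin{equation}
\label{eq:filling}
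-b_2^+(W) \leq q_3(Y) \leq b_2^-(W).
\end{equation}

\subsection{The relative genus bound}

\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Take $W$ from Proposition~\ref{prop:cover}. Its boundary is a rational homology sphere, so $b_2^\pm(W) = \frac12(b_2(W)\pm\sigma(W))$. Since $\frac12(\beta(X)\pm\sigma(X))=\beta^\pm(X)$, equations \eqref{eq:b2} and \eqref{eq:sig} give
\[
b_2^\pm(W) = N\beta^\pm(X) + (N-1)g \pm \Bigl( \frac{s_N(K)}{2} - \frac{N^2-1}{6N}[\Sigma]^2 \Bigr).
\]
Substituting these values into \eqref{eq:filling} gives the two inequalities.
\end{proof}

If $K$ has Alexander polynomial $1$, its signature function vanishes. In that case $Q_N(K) = -q_3(M_N(K))$.

\subsection{Definite cobordisms}
We will estimate $q_3$ by means of the following relation.

\begin{definition}
For rational homology spheres $Y$ and $Y'$, we write $Y \preceq Y'$ if there is a negative definite cobordism from $Y$ to $Y'$ obtained by attaching $2$-handles (possibly none) to $Y \times [0,1]$.
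\end{definition}

This relation is transitive. Moreover, $Y \preceq Y'$ implies $Y \# Y'' \preceq Y' \# Y''$ for any rational homology sphere $Y''$.

\begin{lemma}
\label{lem:monotone}
Let $Y$ and $Y'$ be $\F$-homology spheres.
\begin{enumerate}[(a)]
\item If $Y \preceq Y'$, then $q_3(Y) \leq q_3(Y')$.
\item If some cobordism from $Y$ to $Y'$ consists of at most $k$ two-handles, then $|q_3(Y')-q_3(Y)| \leq k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The first homology of a $2$-handle cobordism is a quotient of $H_1(Y;\Z)$, so it has odd order. Both claims now follow from Theorem~\ref{thm:DLME}(b).
\end{proof}

\begin{lemma}
\label{lem:handle}
Let $L$ be a framed link with non-singular linking matrix $A$. Let $\gamma$ be a knot in its complement, with framing $f$ and with vector of linking numbers $v$.
\begin{enumerate}[(a)]
\item If $f - v^{\mathsf T}A^{-1}v<0$, then $S^3(L) \preceq S^3(L\cup \gamma)$.
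\item Suppose that $A$ is positive definite and that $\gamma$ is a $(-1)$-framed unknot. Let $L'$ be obtained from $L$ by blowing down $\gamma$. Then $L'$ has positive definite linking matrix, and $S^3(L) \preceq S^3(L')$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\mathbb{Q}$, the linking matrix of $L \cup \gamma$ is congruent to $A \oplus \langle f - v^{\mathsf T}A^{-1}v\rangle$. The second summand is the intersection form of the $2$-handle cobordism, which proves (a). In (b) we have $-1-v^{\mathsf T}A^{-1}v<0$, and the linking matrix of $L'$ is $A+vv^{\mathsf T}$.
\end{proof}

We also need two known facts about surgeries on a knot $J$. First, by \cite[Lemma 2.6]{OwensStrle},
\begin{equation}
\label{eq:slopes}
S^3_{r}(J) \preceq S^3_{r'}(J) \qquad \text{for rational numbers } 0<r\leq r'.
\end{equation}
Second, let $C_{p,1}(J)$ denote the cable of $J$ that winds $p \geq 2$ times longitudinally and once meridionally. By \cite[Corollary 7.3]{Gordon},
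\begin{equation}
\label{eq:cable}
S^3_{p+1}\bigl(C_{p,1}(J)\bigr) \cong S^3_{(p+1)/p^2}(J).
\end{equation}

\section{Cyclic covers of Whitehead doubles}
\label{sec:doubles}
Call a knot $J$ \emph{admissible} if it can be unknotted by blowing down a $(-1)$-framed unknot that has linking number zero with $J$. The trefoil $T$ is admissible, because such a blow-down changes a positive crossing to a negative one. The same unknot, taken outside a tubular neighborhood of $T$, turns $C_{p,1}(T)$ into the $(p,1)$-cable of the unknot, which is trivial. Hence all the cables $C_{p,1}(T)$ are admissible.

The point of the next proposition is that the surgery coefficient $r$ does not depend on the companion.

\begin{proposition}
\label{prop:key}
For every $N \geq 2$ there is an integer $r=r(N) \geq 1$ such that
\[
M_N(\Wh(J)) \preceq \#^{N-1} S^3_r(J)
\]
for all admissible knots $J$. For $N=2$ we can take $r=1$.
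\end{proposition}

\begin{proof}
\emph{Step 1: a surgery diagram for the cover.}
We lift the description in Lemma~\ref{lem:description} to the $N$-fold cover of $S^3$ branched along $U$, which is again $S^3$. In the solid torus complementary to $U$, the link $c \cup \eta$ is the Bing double of the core. It is a closed chain of two unknots running once around the solid torus. Its preimage is therefore a closed chain of $2N$ unknots, which we label in cyclic order as
\[
\eta_1,\ c_1,\ \eta_2,\ c_2,\ \dots,\ \eta_N,\ c_N.
\]
Deleting any one of these leaves an ordinary linear chain. The curve $x(J)$ lifts to curves $x_j(J)$, where $x_j(J)$ is a meridian of $\eta_j$ with $J$ tied into it inside a small ball $B_j$.

Each of $c$, $\eta$ and $x(J)$ lies in a ball disjoint from $U$, so Seifert framings lift to Seifert framings. Thus $M_N(\Wh(J))$ is the surgery on this link of $3N$ components, with framing $+1$ on each $c_j$ and framing $0$ on each $\eta_j$ and $x_j(J)$. Listing the components in the order $(c,\eta,x)$, the linking matrix has the block form
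\[
A = \begin{pmatrix} I & B & 0\\ B^{\mathsf T} & 0 & I \\ 0 & I & 0\end{pmatrix}.
\]
This matrix is unimodular. Since $A(u,0,-B^{\mathsf T}u) = (u,0,0)$ for every vector $u$, the upper left block of $A^{-1}$ is the identity.

\smallskip
\emph{Step 2: opening the chain.}
Attach a $2$-handle along a $0$-framed meridian of $c_N$. The quantity in Lemma~\ref{lem:handle}(a) equals $0-1<0$, so this cobordism is negative definite. Its effect on the three-manifold is to erase $c_N$ from the diagram.

Since $J$ is admissible, there is a $(-1)$-framed unknot in $B_N$ that has linking number zero with every component and whose blow-down unknots $x_N(J)$. Attach a $2$-handle along it. By Lemma~\ref{lem:handle}(a) with $v=0$, this cobordism is negative definite as well. Now $x_N$ is a $0$-framed meridian of $\eta_N$, so both can be erased.

Put $\ell=N-1$. We have shown that $M_N(\Wh(J)) \preceq Y(J)$, where $Y(J)$ is the surgery on the linear chain
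\[
\eta_1,\ c_1,\ \eta_2,\ c_2,\ \dots,\ \eta_\ell,\ c_\ell, \qquad \text{with framings } 0,1,0,1,\dots,0,1,
\]
together with the $0$-framed curves $x_1(J),\dots,x_\ell(J)$.

\smallskip
\emph{Step 3: removing the chain.}
Blow down all the $c_j$. The curves $\eta_1,\dots,\eta_\ell$ now form a linear chain with framings $-1,-2,\dots,-2$, and the $x_j(J)$ are still their $0$-framed meridians. We can then blow down $\eta_1, \eta_2,\dots,\eta_\ell$ in this order, since each is a $(-1)$-framed unknot when its turn comes. All of these moves can be done away from the balls $B_j$. So there is a framed link $y=y_1\cup\dots\cup y_\ell$, \emph{independent of $J$}, such that
\[
Y(J) = S^3(y(J)),
\]
where $y(J)$ is obtained by tying $J$ into every component of $y$.

Let $v_j \in \Z^\ell$ record the linking numbers of $\eta_j$ with $x_1,\dots,x_\ell$ at the moment when $\eta_j$ is blown down. The linking matrix of $y$ is $\sum_j v_jv_j^{\mathsf T}$. The $j$-th entry of $v_j$ is $\pm1$ and its later entries vanish, so the $v_j$ form a basis. Hence this linking matrix is positive definite.

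\smallskip
\emph{Step 4: splitting the link.}
Choose a sequence of crossing changes that turns $y$ into the unlink. A crossing of either sign can be changed by blowing down a $(-1)$-framed unknot around its two strands. Indeed, along one of its two axes the crossing is a left-handed half twist, and adding a right-handed full twist switches it. We perform these blow-downs away from the balls where $J$ is tied.

By Lemma~\ref{lem:handle}(b), each blow-down gives a relation $\preceq$ and keeps the linking matrix positive definite. We arrive at a split union of $\ell$ copies of $J$, with positive framings $r_1,\dots,r_\ell$ that do not depend on $J$. Let $r=\max_j r_j$. Using \eqref{eq:slopes}, we conclude that
\[
M_N(\Wh(J)) \preceq Y(J) \preceq S^3_{r_1}(J)\#\cdots\# S^3_{r_\ell}(J) \preceq \#^{\ell} S^3_r(J).
\]
When $N=2$, the link $y$ is a $(+1)$-framed unknot, so $r=1$.
\end{proof}

We now choose the companion so that $r$-surgery on it can be compared with $+1$-surgery on the trefoil.

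\begin{theorem}
\label{thm:compute}
Let $N \geq 2$ be a power of $2$, and let $J=C_{p,1}(T)$ with $p \geq \max\{2,r(N)\}$. Then
\[
Q_N\bigl(\#^n \Wh(J)\bigr) = n(N-1) \qquad \text{for all } n \geq 0.
\]
Moreover, $Q_2(\#^n D)=n$ for all $n \geq 0$.
\end{theorem}

\begin{proof}
We have $r(N) \leq p+1$ and $(p+1)/p^2 \leq 1$. By \eqref{eq:slopes} and \eqref{eq:cable},
\[
S^3_{r(N)}(J) \preceq S^3_{p+1}(J) \cong S^3_{(p+1)/p^2}(T) \preceq S^3_1(T) = -P.
\]
The branched cover of a connected sum of knots is the connected sum of their covers. So Proposition~\ref{prop:key} gives
\[
M_N\bigl(\#^n\Wh(J)\bigr) \preceq \#^{n(N-1)}(-P).
\]
The knot $\#^n\Wh(J)$ has Alexander polynomial $1$. Hence Lemma~\ref{lem:monotone}(a) and \eqref{eq:P} show that $Q_N(\#^n\Wh(J)) \geq n(N-1)$. The opposite inequality is Theorem~\ref{thm:ineq} for a genus $n$ Seifert surface pushed into $B^4$.

For $D=\Wh(T)$, Proposition~\ref{prop:key} directly gives $M_2(D) \preceq S^3_1(T)=-P$, and the rest of the argument is the same.
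\end{proof}

\section{Applications}
\label{sec:applications}

\subsection{H-slice knots}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The knot $\#^nD$ has Alexander polynomial $1$, so it bounds a locally flat disk in $B^4$ \cite{FQ}. We can place this disk in a collar of $\del\Xo$, where it is null-homologous. On the other hand, if $\#^nD$ is smoothly H-slice in $X$, then Theorems~\ref{thm:ineq} and \ref{thm:compute} give
\[
n = Q_2(\#^nD) \leq 2\beta^+(X). \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Choose a power of two $N>n$ and an integer $p \geq \max\{2,r(N)\}$. Define
\[
K_n = \#^n \Wh\bigl(C_{p,1}(T)\bigr).
\]
This knot has Alexander polynomial $1$. Suppose that it bounds a null-homologous surface of genus $g$ in $\Xo$. By Theorems~\ref{thm:ineq} and \ref{thm:compute},
\[
n(N-1) \leq N\beta^+(X)+(N-1)g \leq N\bigl(\beta^+(X)+g\bigr).
\]
Therefore $\beta^+(X)+g \geq n-n/N > n-1$. The left-hand side is an integer, so $g \geq n-\beta^+(X)$.

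Now let $X$ be $\#^a\CP\#^b\bCP$ or $\#^a(S^2\times S^2)$, so that $\beta^+(X)=a$. By Lemma~\ref{lem:upper}, we can give $\min\{a,n\}$ summands of $K_n$ null-homologous disks in distinct summands of $X$. Give each remaining summand of $K_n$ its Seifert surface of genus one. The boundary connected sum of these pieces is a null-homologous surface of genus $\max\{n-a,0\}$.
\end{proof}

\subsection{Two-sided bounds}
To bound $\beta^+$ and $\beta^-$ with a single knot, we arrange for $Q_2$ and $Q_4$ to be large with opposite signs. Cabling lets us hide a summand from the double cover. Below, $M_1(J)$ means $S^3$.

\begin{lemma}
\label{lem:cablecover}
There is a constant $k_0$ with the following property. For every knot $J$ and for $N \in \{2,4\}$, there is a cobordism consisting of at most $k_0$ two-handles from $M_N(C_{2,1}(J))$ to $M_{N/2}(J)\# M_{N/2}(J)$.
\end{lemma}

\begin{proof}
The meridian of $J$ has linking number $2$ with the cable, and the longitude has linking number $0$. So the preimage of the exterior of $J$ in $M_N(C_{2,1}(J))$ consists of two copies of its $(N/2)$-fold cyclic cover. The rest of $M_N(C_{2,1}(J))$ is a branched cover $V_N$ of the solid torus, and $V_N$ does not depend on $J$.

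On each of the two boundary tori of $V_N$, take a curve covering the meridian of $J$. Attach $2$-handles along these curves, with the framings given by the tori. Such a surgery along a curve on a separating torus produces the connected sum of the corresponding Dehn fillings of the two sides. We thus obtain $M_{N/2}(J)\# M_{N/2}(J)\# R_N$, where $R_N$ is a Dehn filling of $V_N$ that does not depend on $J$. Finally, $R_N$ can be turned into $S^3$ by attaching a fixed number of $2$-handles.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:both}]
We may assume that $m \geq 0$. Put $n=2m+k_0$ and $k=6n+2m+k_0$. Let $\overline{D}$ be the mirror of $D$, and define
\[
K = (\#^n D)\ \#\ C_{2,1}\bigl(\#^{k}\,\overline{D}\bigr).
\]
This knot has Alexander polynomial $1$. Suppose that it bounds a null-homologous surface of genus $g$ in $\Xo$.

By Lemma~\ref{lem:cablecover}, at most $k_0$ two-handles take $M_2(K)$ to $M_2(\#^nD)$. Lemma~\ref{lem:monotone}(b) and Theorem~\ref{thm:compute} then give $Q_2(K) \geq n-k_0=2m$. By Theorem~\ref{thm:ineq}, we have $2m \leq 2\beta^+(X)+g$, so $g \geq m-\beta^+(X)$.

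By Step 1 in the proof of Proposition~\ref{prop:key}, $M_4(D)$ is a surgery on a link with $12$ components. So $12$ two-handles, attached along $0$-framed meridians, take it to $S^3$. Combining this with Lemma~\ref{lem:cablecover}, we see that at most $12n+k_0$ two-handles take $M_4(K)$ to
\[
\#^{2k}M_2(\overline{D}) = -M_2(\#^{2k}D).
\]
This manifold has $q_3=2k$, by Theorem~\ref{thm:compute} and Theorem~\ref{thm:DLME}(a). Hence
\[
-Q_4(K) = q_3(M_4(K)) \geq 2k-12n-k_0 \geq 4m.
\]
By Theorem~\ref{thm:ineq}, we have $4m \leq 4\beta^-(X)+3g$, so $g \geq m-\beta^-(X)$.
\end{proof}

\subsection{Slice links}
We first extend Theorem~\ref{thm:main} to all classes that vanish modulo $2$, with no condition on the self-intersection.

\begin{proposition}
\label{prop:even}
Suppose that $\#^nD$ bounds a surface $\Sigma \subset \Xo$, orientable or not, with $[\Sigma]=0 \in H_2(X;\F)$. Then $n \leq 2\beta(X)+b_1(\Sigma)$.
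\end{proposition}

\begin{proof}
Take $W$ from Proposition~\ref{prop:cover}, with $N=2$. Theorem~\ref{thm:compute} and \eqref{eq:filling} give $n \leq b_2^+(W)$. By \eqref{eq:b2}, we have $b_2^+(W) \leq b_2(W)=2\beta(X)+b_1(\Sigma)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Fix $n>2\beta(X)$. Let $m=\beta(X)+1$ in general, and $m=\beta(X)/2+1$ if $X$ is spin. Let $L$ be the split union of $m$ copies of $\#^nD$. Each component is topologically slice, so $L$ bounds disjoint locally flat disks in $B^4$.

Suppose that $L$ bounds disjoint smooth disks $\Delta_1,\dots,\Delta_m$ in $\Xo$. We claim that their classes in $H_2(X;\F)$ are linearly dependent. This is clear when $m>\beta(X)$. If $X$ is spin, the mod $2$ intersection form is non-degenerate and alternating; in particular, $\beta(X)$ is even. Since the disks are disjoint and $L$ is split, the classes $[\Delta_i]$ are pairwise orthogonal. They therefore span an isotropic subspace, which has dimension at most $\beta(X)/2<m$. This proves the claim.

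Choose a non-empty set $I$ with $\sum_{i\in I}[\Delta_i]=0$ in $H_2(X;\F)$. Join the disks $\Delta_i$, for $i \in I$, by the bands that form the connected sum of their boundaries. We obtain a disk with boundary $\#^{n|I|}D$ whose class vanishes modulo $2$. Proposition~\ref{prop:even} gives $n|I| \leq 2\beta(X)$, contrary to the choice of $n$.
\end{proof}

\section{Open problems}
\label{sec:open}
Theorem~\ref{thm:ineq} only concerns classes that vanish modulo $2$. Some restriction is unavoidable in a bound that depends only on Betti numbers, since every knot is slice in $S^2\times S^2$. In particular, our methods do not decide whether every knot is slice in the K3 surface \cite[Question 6.1]{MMP}. They also leave open the definite case.

\begin{question}
Is there, for every $a$, a topologically slice knot that bounds no smooth disk in $(\#^a\CP)^\circ$, in any homology class?
\end{question}

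The companion in Theorem~\ref{thm:sharp} depends on $n$. For the fixed knot $D$, Theorem~\ref{thm:main} and Lemma~\ref{lem:upper} determine the answer to the following question only up to a factor of $2$.

\begin{question}
What is the least $a$ such that $\#^nD$ is H-slice in $\#^a\CP\#^b\bCP$ for some $b$? Is it $n$?
\end{question}

Finally, one can hope for a sharp form of Theorem~\ref{thm:both}.

\begin{question}
Given $m,n \geq 1$, is there a topologically slice knot that is H-slice in $\#^a\CP\#^b\bCP$ exactly when $a \geq m$ and $b \geq n$?
\end{question}

\end{document}
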